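\documentclass[11pt]{llncs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{A 1.499-Approximation for Metric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Determining how well the metric Traveling Salesman Problem can be approximated
is a central open question. In fifty years, the bound of $\frac32$ due to
Christofides and Serdyukov has been improved by no more than $10^{-7}$. We give
a randomized polynomial-time algorithm with ratio $1.499$. It first computes a
polynomial list of paths from which a near-optimal solution can be assembled,
and then rounds a linear program over these paths. The analysis needs no
hierarchy of near-minimum cuts, and all its constants can be checked by hand.
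\end{abstract}

\section{Introduction}

The approximability threshold of the metric Traveling Salesman Problem (TSP)
has been pursued from both sides. On the side of hardness, the bound
$\frac{220}{219}$ of Papadimitriou and Vempala \cite{PV} was raised to
$\frac{185}{184}$ by Lampis \cite{Lampis}, whose reduction passes through
specially structured intermediate problems. That approach has since given
$\frac{123}{122}$ \cite{KLS}, $\frac{117}{116}$ \cite{CC} and
$\frac{111}{110}$ \cite{NRT}.

On the side of algorithms, there has been substantial progress in special
cases. Graphic TSP admits ratio $1.4$ \cite{OSS,MS,SV} and, very recently, a
ratio below $\frac43$ \cite{BSS}. Half-integral instances admit ratio $1.49776$
\cite{KT}. For general metrics, however, the $\frac32$ of Christofides and
Serdyukov \cite{Chr,Ser} stood until Karlin, Klein and Oveis Gharan \cite{KKO}
obtained $\frac32-10^{-36}$. Gurvits, Klein and Leake \cite{GKL} improved this
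to $\frac32-10^{-34}$. The strongest bound we know of in the literature is
$\frac32-10^{-7}$, proved by Gupta, Sohrabi and Tun\c{c}el \cite{GST} for the
integrality gap of the subtour linear program (LP).

\textbf{Overview}: The method of Christofides takes a connected graph and pays
half of the optimum to correct its parities. To pay less on an edge, one would
like all near-minimum cuts containing that edge to be even. There can be
arbitrarily many such cuts, and a random spanning tree need not make all of
them even with constant probability. This is the main difficulty in
\cite{KKO}.

We avoid it by rounding an LP whose variables are whole paths. In such an LP
one can demand that a set with a near-minimum cut is usually visited in one
stretch. If we build our graph from randomly drawn paths, then with constant
probability this set contains \emph{no vertex of odd degree}. All cuts inside
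it are then even at once, however many they are. One case remains, that of two
sets which are seldom visited consecutively. It involves only two parities,
and an elementary fact about maximum entropy trees suffices for it.

To obtain such an LP we follow the modular plan of \cite{Lampis} and go through
intermediate instances. We first split an arbitrary metric into pieces that
have bounded dimension at small scales. We then use the approximation scheme of
Bartal, Gottlieb and Krauthgamer \cite{BGK}, together with forced edges, to
list polynomially many candidate paths in each piece. Both steps lose only a
factor $1+O(\epsilon)$.

Our main result follows from Lemmata \ref{lem:pieces}, \ref{lem:routes} and
\ref{lem:round}.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$ there is a randomized polynomial-time algorithm
for metric TSP whose tour has expected cost at most
$(\frac32-\frac1{960}+\epsilon)$ times the optimum. In particular, metric TSP
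has a $1.499$-approximation.
\end{theorem}

\section{Preliminaries}

The input is a finite metric space $(V,d)$. A \emph{tour} of a vertex set is a
connected multi-graph on that set with all degrees even. For $X\subseteq V$ let
$\OPT(X)$ be the least cost of a tour of $X$, and let $\OPT=\OPT(V)$. By
shortcutting, $\OPT(X)$ is attained by a Hamiltonian cycle and is monotone in
$X$. We write $\delta(S)$ for the set of edges leaving $S$. For a vector $x$ on
the edges, $x(F)=\sum_{e\in F}x_e$, and $x(S,S')$ is the total value of the
edges between $S$ and $S'$.

If $\Gamma$ is a tree and $T$ is an even-sized set of its vertices, we can take
each edge of $\Gamma$ once or twice so that exactly the vertices of $T$ have
odd degree. We call this \emph{fixing parities along} $\Gamma$. A $T$-join is
an edge set whose odd-degree vertices are exactly $T$. Following Wolsey
\cite{Wol}, we bound the cost of joins as follows.

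\begin{theorem}[\cite{EJ}]\label{thm:join}
Let $c\ge0$ be edge costs on a complete graph and let $|T|$ be even. A cheapest
$T$-join can be found in polynomial time. It costs at most $\sum_e c_ey_e$ for
every $y\ge0$ such that $y(\delta(S))\ge1$ whenever $|S\cap T|$ is odd.
\end{theorem}

A set is \emph{$r$-separated} if its points are pairwise at distance at least
$r$. An \emph{$r$-net} is a maximal $r$-separated subset. We say that $X$ is
\emph{$\Lambda$-doubling up to scale $R$} if, for all $0<r\le R$, every
$r/2$-separated subset of diameter at most $2r$ has at most $\Lambda$ points.
Every subset of diameter at most $2r$ is then covered by $\Lambda$ sets of
diameter at most $r$. If this holds at all scales, $X$ is
\emph{$\Lambda$-doubling}. It suffices to check scales up to half the diameter
of $X$.

\begin{theorem}[\cite{BGK}]\label{thm:BGK}
For fixed $\Lambda$ and $\eta>0$ there is a randomized polynomial-time
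algorithm which, with constant probability, finds a $(1+\eta)$-approximate tour
of a $\Lambda$-doubling metric.
\end{theorem}

By repetition, all our calls to this algorithm succeed except with
exponentially small probability. We assume from now on that they do. A failure
has a negligible effect on the expected cost, since we can always fall back on
the tour of Christofides.

\subsection{Forced edges}

Let $J$ be a multi-set of \emph{links}, each joining two distinct points of a
set $Z$. A \emph{completion} of $J$ is a multi-graph on $Z$ which together with
$J$ forms a tour of $Z$. The links are not counted in its cost. Let $\mu(Z)$ be
the cost of a minimum spanning tree of $Z$. We find completions by subdividing
the links, a device used for hardness in \cite{Lampis}.

\begin{lemma}\label{lem:forced}
Fix $\Lambda$, $k$ and $0<\eta\le1$. If $Z$ is $\Lambda$-doubling and
$|J|\le k$, we can find in randomized polynomial time a completion of $J$ whose
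cost exceeds the minimum by at most $\eta\mu(Z)$.
\end{lemma}

\begin{proof}
Assume $|Z|\ge2$ and write $\mu=\mu(Z)$. Fixing parities along a spanning tree
shows that the cheapest completion has cost $c^*\le2\mu$. Add to the complete
graph on $Z$, for each link, a new path of four edges of length $2\mu$ between
its endpoints. The resulting metric is $(\Lambda+3k)$-doubling and has a tour
of cost $8\mu|J|+c^*\le(8k+2)\mu$. Theorem \ref{thm:BGK} thus gives a tour of
cost at most $8\mu|J|+c^*+\eta\mu$, which we expand into edges of our graph.

On a new path, the four multiplicities have the same parity and at most one is
zero. If they were even, the path would cost at least $12\mu$ and the tour at
least $8\mu|J|+4\mu$, which is too much. So they are odd on every new path, and
the edges inside $Z$ form the desired completion. \qed
\end{proof}

\section{Intermediate Instances}

A \emph{depot instance} consists of a set $X\subseteq V$, a number $R$ and a
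new vertex $s$. Edges inside $X$ cost $c_{uv}=d(u,v)$, and all edges at $s$
cost $R$. These costs need not be metric. A \emph{route} is a non-empty simple
path in $X$ with both ends joined to $s$. In this section we reduce TSP to
depot instances that come with a list of routes, some of which partition $X$ at
near-optimal cost.

\subsection{Crowded Points}

Scale the metric so that distinct points are at distance more than $2$. Compute
nets $V=N_0\supseteq N_1\supseteq\cdots$, where $N_i$ is a $2^i$-net of $V$, by
extending them greedily from the coarsest. Given an integer $A\ge1$, call
$u\in N_i$ \emph{crowded} if at least $64A$ points of $N_i$ are within distance
$A2^i$ of it. Let $C_i$ be the set of points of $N_i$ within distance $A2^i$ of
a crowded point of $N_i$.

The next lemma implies that at most scales there is very little crowding. It
is in the spirit of the multi-scale estimates for rectifiable curves
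\cite{Jones,Schul}.

\begin{lemma}\label{lem:crowd}
$\sum_i 2^i|C_i|\le 8\lceil\log_2(100A)\rceil\cdot\OPT$.
\end{lemma}

\begin{proof}
We show that each residue class of indices modulo $\lceil\log_2(100A)\rceil$
contributes at most $8\OPT$. Embed $V$ isometrically in $\ell_\infty^{|V|}$, so
that an optimal tour becomes a closed polygonal curve. To each pair $(u,i)$
with $u\in C_i$ we will assign a finite union of intervals
$I\subseteq[0,2^i/4]$. Its \emph{moat} is $\{p:\|p-u\|\in I\}$, and the
\emph{width} of the moat is the measure of $I$. The curve visits $u$ and a
point at distance at least $2^i$ from $u$, so its length inside the moat is at
least the width. Hence disjoint moats have total width at most $\OPT$.

We process the indices of the class in decreasing order. We maintain that after
scale $r=2^i$ any two moats are at distance at least $r/2$. At scale $r$, choose
a maximal set of crowded points at pairwise distance more than $2Ar$, and
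assign each point of $C_i$ to the nearest of these centers. Each resulting
cluster has at least $64A$ points and lies within $3Ar$ of its center.

The old moats are at least $50Ar$ apart, so the ball of radius $4Ar$ around a
center meets at most one of them. We make that moat avoid the ball by deleting
an interval of length at most $8Ar$ from its set $I$. After doing this for all
centers, we give each point of $C_i$ the interval $[0,r/4]$. The invariant is
preserved. A cluster of $m$ points increases the total width by at least
$mr/4-8Ar\ge mr/8$, and the bound follows. \qed
\end{proof}

\subsection{Bounded Dimension}

As in \cite{BGK}, we go through the scales in increasing order and split off
regions that are expensive for their scale. Lemma \ref{lem:crowd} lets us do
this without any assumption on the metric.

Let $\epsilon=1/D$ for an integer $D\ge100$. Choose an integer $K$ with
$(1+\epsilon)^K\ge64(3K+2)D+1$, and set
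\[
A=(3K+2)D,\quad M=64A,\quad Q=MD^2,\quad
b=8Q\lceil\log_2(100A)\rceil,\quad B=2^b.
\]
Select the residue class modulo $b$ that minimizes $\sum 2^i|C_i|$. By Lemma
\ref{lem:crowd}, on this class
\begin{equation}\label{eq:crowd}
Q\sum 2^i|C_i|\le\OPT.
\end{equation}
We run one round for each $i\ge0$ in the class, in increasing order, ending
with the first for which $2^i$ is at least the diameter of $V$.

We keep a set $U$ of \emph{present} points, some of which are \emph{required}.
Initially all points are present and required. Consider a round, and write
$R=2^i$, $N=N_i$, $C=C_i$. The points of $N$ will always be present and
required when it starts.

\medskip\noindent\textbf{Weights.}
For $v\in U$ let $\nu(v)$ be a nearest point of $N$. Take a cheapest forest on
$U$ that connects every point to $N$, and root its trees at $N$. Let $w(v)$ be
the length of the parent edge of $v$, with $w=0$ on $N$. By minimality
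$w(v)\le d(v,\nu(v))<R$. \emph{Mark} $u\in N$ if it is crowded or if
$w(\nu^{-1}(u))>QR$. Let $U_\rho$ be the set of present points within distance
$\rho$ of a marked point.

\medskip\noindent\textbf{Radius.}
At most $w(U_R)/(QR)$ marked points are not crowded, and each of them has fewer
than $M$ net points within distance $AR$. Therefore
\begin{equation}\label{eq:count}
QR\,|N\cap U_{AR}|\le QR|C|+Mw(U_R).
\end{equation}
Let $g_k=w(U_{(3k+1)DR})+QR|C|$. For $v\in U_{(3K+1)DR}$, either $\nu(v)$ is
marked and $v\in U_R$, or $\nu(v)$ is an unmarked point of $N\cap U_{AR}$. So
(\ref{eq:count}) gives $g_K\le(M+1)g_0$. By the choice of $K$ there is a $k<K$
with $g_{k+1}\le(1+\epsilon)g_k$. Put $\rho=(3k+2)DR$ and
$Y=N\cap U_{\rho+2DR}$.

\medskip\noindent\textbf{Skeleton.}
Join points of $Y$ at distance at most $2DR$, and let $F$ be a spanning forest
of this graph. Then consider in turn each point of
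$U_{\rho+DR}\setminus U_\rho$ that is not yet in $F$. Follow parent edges from
it, adding them to $F$, until a point already in $F$ is reached or the length
traversed is at least $R$. If no point of $F$ was reached, also join the last
point $v$ to $\nu(v)$.

Such a walk stays within $2R$ of its start. So its points $v$ lie in
$U_{\rho+2DR}\setminus U_{\rho-DR}$ and have $\nu(v)\in Y$. Consecutive points
have their nearest net points within $3R$ of each other. It follows that every
vertex $v$ of the forest $F$ is in the same tree as $\nu(v)$.

\medskip\noindent\textbf{Pieces.}
Let $Z=U_\rho\setminus V(F)$. For each tree $\Gamma$ of $F$ let
$Z_\Gamma=\{v\in Z:\nu(v)\in V(\Gamma)\}$. The required points of $Z_\Gamma$,
if any, form a \emph{piece}, which we regard as a depot instance with parameter
$R$. Remove $Z$ from $U$. Choose in each tree a \emph{representative} from $Y$.
The points of $Y$ that are neither representatives nor in $N_{i+b}$ cease to be
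required. This ends the round.

\medskip
Let $(X_1,R_1),\ldots,(X_m,R_m)$ be the pieces of all rounds, and let $X_0$ be
the set of points that are present and required at the end.

\begin{lemma}\label{lem:pieces}
With $\Lambda=2+M+4MQB$, the following hold.
\begin{enumerate}
\item[(a)] $X_0$ is $\Lambda$-doubling, and each piece $X_j$ is
$\Lambda$-doubling up to scale $R_j/B$.
\item[(b)] $\OPT(X_0)+\sum_{j\ge1}(\OPT(X_j)+2R_j)\le(1+O(\epsilon))\OPT$.
\item[(c)] A tour of $X_0$ and tours of the depot instances can be combined in
polynomial time into a tour of $V$, at extra cost $O(\epsilon)\OPT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the end of the round at scale $R$, and let $R/B\le r\le R$. Take
an $r/2$-separated set of present and required points with diameter at most
$2r$. It contains at most one representative and at most one point of
$N_{i+b}$. Its other points lie outside $Y$, hence farther than
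$\rho-DR\ge DR$ from all marked points.

From each of these points follow parent edges, and collect the points reached
while the length traversed is less than $r/4$. The collections are disjoint.
Each contains a net point or has weight at least $r/4$. For collected points
$v$, the net points $\nu(v)$ are unmarked and within $6R$ of each other. So
there are fewer than $M$ of them, and the collected weight is at most $MQR$.
Our set thus has at most $2+M+4MQR/r\le\Lambda$ points.

The set of present and required points only shrinks, the ranges $[R/B,R]$ of
consecutive rounds are adjacent, and scales $r\le1$ are trivial. This proves
(a).

(b) For a round, let $\phi=d(F)+R|Y|$, where $d(F)$ is the length of $F$. By
(\ref{eq:count}) we have $R|Y|\le\epsilon^2g_k$. The forest on $Y$ costs at
most $2DR|Y|$, and the walks cost at most $2(g_{k+1}-g_k)\le2\epsilon g_k$.
Every point of $U_{\rho-DR}$ outside $N$ is in $Z$, so
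\[
\phi\le5\epsilon g_k\le5\epsilon\,(w(Z)+QR|C|).
\]
Suppose we replace the parent edges of $Z$ by a tour of each non-empty
$Z_\Gamma$ and one edge from it to $N$. Every point is still connected to $N$.
Hence $w(Z)\le\sum_\Gamma\OPT(Z_\Gamma)+\phi$.

Let $\Phi$ be the sum of $\phi$ over all rounds. Let $\Sigma$ be the sum of
$\OPT(Z_\Gamma)$ over all rounds and trees, plus $\OPT(U)$ for the final $U$.
Using (\ref{eq:crowd}) we get
\begin{equation}\label{eq:phi}
\Phi\le5\epsilon\,(\Sigma+\Phi+\OPT).
\end{equation}

To bound $\Sigma$ we maintain a tour $H$ of $U$, starting with an optimal tour
of $V$. In each round we treat every edge with an endpoint in $Z$ as follows.
\begin{itemize}
\item Suppose its length is at most $DR$, and one endpoint is in $Z_\Gamma$.
The other endpoint is in $U_{\rho+DR}\subseteq Z\cup V(F)$, and the two nearest
net points are within $2DR$ of each other. So the edge lies inside
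$Z_\Gamma\cup V(\Gamma)$. We remove it from $H$ and give it to $\Gamma$.
\item Otherwise, we move each endpoint $v\in Z$ to $\nu(v)$, and give a new
edge $v\nu(v)$ to the tree containing $\nu(v)$.
\end{itemize}
If every set $Z_\Gamma\cup V(\Gamma)$ is contracted, these steps change only
loops. Fixing parities along each $\Gamma$ therefore turns $H$ into a tour of
$U\setminus Z$. In the edges given to $\Gamma$, every point of $Z_\Gamma$ has
its old even degree and is connected to $\Gamma$. Fixing parities along
$\Gamma$ turns them into a tour of $Z_\Gamma\cup V(\Gamma)$.

The edges ever placed in $H$ have total initial length at most $\OPT+2\Phi$.
Consider one with initial length $\ell$, moved for the last time at scale $R$.
Its earlier moves total at most $2R$, so $DR<\ell+2R$. All its moves together
total at most $4R\le5\epsilon\ell$. Each move is counted twice, once in the
length of the edge and once as a new edge. Thus
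\[
\Sigma\le(1+10\epsilon)(\OPT+2\Phi)+2\Phi.
\]
With (\ref{eq:phi}) this gives $\Phi=O(\epsilon)\OPT$ and
$\Sigma\le(1+O(\epsilon))\OPT$. Since $\sum_jR_j\le\Phi$, we obtain (b).

(c) For each tree $\Gamma$ take the tour of its piece, if it has one. Replace
every edge $sv$ by the cheaper edge $\nu(v)v$, and fix parities along $\Gamma$.
This costs at most $2\Phi$ overall. Add the tour of $X_0$. All degrees are now
even. When a point stops being both present and required, it is connected to a
representative, which stays present and required through that round. By
backward induction on the rounds, every point is connected to $X_0$. \qed
\end{proof}

\subsection{Routes}

We now list routes for a single piece. The idea is to cut it into small cells
that a good tour enters only a constant number of times. For each cell we can
afford to try all ways of entering and leaving.

\begin{lemma}\label{lem:routes}
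Fix $\epsilon,\Lambda,B$. Given a depot instance $(X,R)$ with $X$
$\Lambda$-doubling up to scale $R/B$, we can compute in randomized polynomial
time a list of routes, some of which partition $X$ and have total cost at most
$(1+4\epsilon)\OPT(X)+2R$.
\end{lemma}

\begin{proof}
Let $r=R/(3B)$ and fix an ordered $r$-net of $X$. For $\rho\in[r,2r]$, partition
$X$ into \emph{cells} by assigning each point to the first net point within
distance $\rho$. Cells have diameter at most $4r$, so they are
$\Lambda$-doubling. Each point has at most $\Lambda^2$ net points within
distance $3r$. Hence, for uniformly random $\rho$, an edge of length $\ell$
crosses between cells with probability at most $\Lambda^2\ell/r$. For some
$\rho$, an optimal Hamiltonian cycle has $m\le\Lambda^2\OPT(X)/r$ crossing
edges. Only $O(|X|^2)$ partitions arise, so we can try them all and merge the
lists. For the right partition, the cells $Z$ satisfy
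\[
\sum_Z\mu(Z)\le\OPT(X)+4rm\le(1+4\Lambda^2)\OPT(X).
\]

There is a constant $k$ bounding the size of any
$(\epsilon r/\Lambda^2)$-separated subset of a cell. Orient the cycle. If it
enters a cell more than $k$ times, two entering edges $uv$ and $u'v'$ have
$d(v,v')<\epsilon r/\Lambda^2$. Replacing them by $uu'$ and $vv'$ gives a
Hamiltonian cycle with fewer crossing edges, at extra cost at most $2d(v,v')$.
After at most $m$ such steps, of total cost at most $2\epsilon\OPT(X)$, every
cell is entered at most $k$ times.

For every cell and every multi-set $J$ of at most $k$ links in it, the
algorithm applies Lemma \ref{lem:forced} with $\eta=\epsilon/(1+4\Lambda^2)$.
It fixes an Euler walk of the completion together with $J$, and cuts it at the
links (anywhere, if $J$ is empty). It then keeps only the first occurrence of
each point. The non-empty paths that remain are called \emph{segments}. The
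list consists of all routes whose path is a concatenation of at most
$g=\lceil6B\Lambda^2/\epsilon\rceil$ segments, each taken in either direction.
It has polynomial size.

To see that the list suffices, modify our cycle one cell at a time. Regard each
excursion outside the cell as a link between the point where it leaves and the
point where it returns. These points are distinct unless the cell is a single
point, in which case there is nothing to modify. The edges inside the cell form
a completion of the links. Replace them by the computed completion, and
traverse its Euler walk with the excursions in place of the links. The walks
already placed in other cells are unchanged up to reversal. The total extra
cost is at most $\epsilon\OPT(X)$.

After shortcutting, we have a Hamiltonian cycle of cost at most
$(1+3\epsilon)\OPT(X)$ made of at most $\max(m,1)$ segments. Cut it into at
most $m/g+1$ groups of at most $g$ segments. Joining the groups to $s$ costs at
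most $2R(m/g+1)\le\epsilon\OPT(X)+2R$. \qed
\end{proof}

\section{TSP}

\subsection{Construction}\label{sec:construction}

From now on we are given a depot instance and a list of routes. Our LP has a
variable $z_P\ge0$, called the \emph{weight}, for each route $P$. Let $x_e$ be
the total weight of the routes using the edge $e$, counted with multiplicity.
An \emph{interval} of a route is a set of consecutive vertices of its path in
$X$. For non-empty $S\subseteq X$ define
\[
\sigma(S)=\tfrac12x(\delta(S))-1,\qquad
q(S)=\sum_{P:\ S\text{ is an interval of }P}z_P .
\]
We call $\sigma(S)$ the \emph{slack} of $S$. The LP minimizes
$c(x)=\sum_ec_ex_e$ subject to
\begin{equation}\label{eq:LP}
\sum_{P\ni v}z_P=1\quad(v\in X),\qquad
q(S)\ge1-\sigma(S)\quad(\emptyset\ne S\subseteq X).
\end{equation}

If $P$ meets $S$ in $k_P(S)$ maximal intervals, then
$1+\sigma(S)=\sum_Pz_Pk_P(S)$. A partition of $X$ into routes is therefore
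feasible: either it visits $S$ in one stretch and $q(S)=1$, or $\sigma(S)\ge1$.

The equations alone imply $\sigma\ge0$, with equality on singletons. So the
minimum cut of $x$ has value $2$, and an inequality can only be violated on a
cut of value less than $4$. Cuts within twice the minimum can be enumerated in
polynomial time \cite{NNI}. Hence the ellipsoid method solves the LP.

Counting edges gives two identities that we will need:
\begin{align}
\sigma(S\cup S')&=1+\sigma(S)+\sigma(S')-x(S,S')
&&\text{if }S\cap S'=\emptyset,\label{eq:disj}\\
\sigma(S\cup S')&=\sigma(S)+\sigma(S')-\sigma(S\cap S')
-x(S\setminus S',S'\setminus S)&&\text{otherwise.}\label{eq:cross}
\end{align}

We now define two random connected multi-graphs on $X\cup\{s\}$.

\medskip\noindent\textbf{The ear graph.}
Draw routes independently, with probabilities proportional to their weights,
until $X$ is covered. When a route is drawn, call a vertex of $X$ on it
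\emph{new} if it lies on no earlier route. An \emph{ear} is a maximal subpath
of new vertices together with the two \emph{end edges} by which the route
enters and leaves it. For each ear, add its edges to the graph and pick one of
its end edges by an independent fair coin. Delete that edge unless it is
incident on $s$.

This is a variant of the first-entrance trees of Aldous and Broder
\cite{Ald,Bro}, with routes in place of a random walk. Repeated draws of a
route have no effect, so the graph can be sampled in polynomial time. It is
connected, because every ear stays attached to $s$ or to an earlier route.

The first route through a vertex $v$ is a given $P\ni v$ with probability
$z_P$. Consider an edge $uv$ of $P$ inside $X$. When $P$ is drawn, this edge is
kept with probability $1$, $\frac12$ or $0$, according to whether two, one or
none of $u,v$ are new. So $P$ contributes it with probability
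$\frac12z_P+\frac12z_P=z_P$. An edge $sv$ of $P$ is kept exactly when $v$ is
new, again with probability $z_P$. Thus the ear graph has expected cost $c(x)$.

\medskip\noindent\textbf{The entropy graph.}
If we always deleted the picked edge, we would get a random spanning tree. Its
vector $x'$ of edge probabilities is $x$ with the values at $s$ halved. So $x'$
is in the spanning tree polytope, and we can sample from the maximum entropy
distribution, as in \cite{OSS,KKO}.

\begin{theorem}[\cite{AGMOS,BBL}]\label{thm:ent}
Given $x'$ in the spanning tree polytope and $\gamma>0$, we can sample, in time
polynomial in the input size and $1/\gamma$, a spanning tree that contains each
edge $e$ with probability at most $(1+\gamma)x'_e$. For every fixed edge set,
the number of tree edges in it is distributed as a sum of independent Bernoulli
variables.
\end{theorem}

Fix $0<\zeta\le10^{-4}$ and take $\gamma=\zeta/|X|$. The entropy graph consists
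of this tree and, independently for each $v$, an extra copy of $sv$ with
probability $x_{sv}/2$. Its expected cost is at most $(1+\zeta)c(x)$. The number
of its edges in $\delta(S)$ is a sum of independent Bernoulli variables. All
spanning trees have $|X|$ edges, so the mean of this number is within $\zeta$
of $x(\delta(S))$.

\medskip\noindent\textbf{The algorithm.}
Let $G$ be the ear graph with probability $\frac45$ and the entropy graph with
probability $\frac15$. Let $T$ be the set of odd-degree vertices of $G$. Output
$G$ together with a cheapest $T$-join.

\subsection{From Routes to Parities}

Call $S\subseteq X$ \emph{even} or \emph{odd} according to the parity of
$|S\cap T|$, which is also the parity of the number of edges of $G$ in
$\delta(S)$. The next lemma is the reason for working with routes. Its bounds
do not depend on the size of $W$.

\begin{lemma}\label{lem:ear}
Let $W\subseteq X$ have slack $t\le1$. In the ear graph:
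\begin{enumerate}
\item[(a)] if $t\le\frac12$, then $W\cap T=\emptyset$ with probability at least
$(1-t)(1-2t)/8$;
\item[(b)] any two given subsets of $W$ are both even with probability at least
$(1-t)^2/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\ge1$ be the total weight of the routes meeting $W$. Let $\mathcal A$ be
the event that the first of them to be drawn has $W$ as an interval, and that
both its edges in $\delta(W)$ are kept.

Suppose $W$ is an interval of $P$, and $P$ is the first route to meet $W$. Then
$W$ lies in a single ear. Call an edge of $P$ in $\delta(W)$ \emph{safe} if its
endpoint outside $W$ is new or is $s$. A safe edge is never deleted. An unsafe
edge is an end edge of the ear, and is deleted exactly when the coin picks it.
So both edges are kept with probability half the number of safe edges.

Consider one of these two edges, with outer endpoint $v$. If $v\ne s$, then $P$
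is the first route to meet $W\cup\{v\}$ with probability at least $z_P/(h+1)$.
If $v=s$, the edge is always safe. Summing over $P$ and using (\ref{eq:LP}),
\[
\Pr[\mathcal A]\ge\frac{q(W)}{h+1}\ge\frac{1-t}{h+1}.
\]

Condition on any history up to and including this route in which $\mathcal A$
holds. At this moment every vertex of $W$ has degree two. Let $n_1$ and $n_2$
count the later ears with exactly one, respectively two, end edges at $W$. Such
an end edge joins $W$ to a vertex $v$ that is still uncovered, and belongs to
the first route through $v$. Therefore
\[
\E[n_1+2n_2]\le x(\delta(W))=2(1+t).
\]
An ear counted by $n_2$ is the stretch of some route $P'$ between two
consecutive maximal intervals in $W$. A given stretch becomes an ear only if
$P'$ is the first route through its first vertex, which has probability at most
$z_{P'}$. Therefore
\[
\E[n_2]\le\sum_{P'\text{ meets }W}z_{P'}\,(k_{P'}(W)-1)=1+t-h.
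\]

Now fix the later routes and suppose that $n_2=0$. With probability $2^{-n_1}$
the coins delete all later edges at $W$, and then $W\cap T=\emptyset$. For
non-negative integers $n_1,n_2$ we have
\[
\ind[n_2=0]\,2^{-n_1}\ge\frac12-\frac{n_1+2n_2}{8}-\frac{n_2}{4},
\]
and the right-hand side has expectation at least $(h-2t)/4$. The probability in
(a) is thus at least $\frac{(1-t)(h-2t)}{4(h+1)}$, which is smallest at $h=1$.

For (b), suppose again that $n_2=0$. Each coin adds either zero or a fixed
vector to the pair of parities. So the pair is uniform on a subspace of
$\mathbb F_2^2$, and is zero with probability at least $\frac14$. Since
$\Pr[n_2=0]\ge h-t$, the probability in (b) is at least
$\frac{(1-t)(h-t)}{4(h+1)}$. This too is smallest at $h=1$. \qed
\end{proof}

Part (b) is weak for two sets whose union has large slack. In that range the
entropy graph takes over. Parity estimates for Bernoulli sums of the kind used
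below also appear in \cite{KKO}.

\begin{lemma}\label{lem:pair}
Let $S_1,S_2\subseteq X$ be equal or disjoint, each with slack at most
$\frac17$. Then both are even in $G$ with probability at least $\frac1{60}$.
\end{lemma}

\begin{proof}
Let $W=S_1\cup S_2$ and $t=\sigma(W)$. If $t\le1$, the ear graph contributes
probability at least $(1-t)^2/10$. For $t\le0.58$ this is at least $0.0176$ and
we are done. So assume $t>0.58$. Then the sets are disjoint, and $t\le\frac97$
by (\ref{eq:disj}).

Let $L$ be the number of edges of the entropy graph in some cut. It is a sum of
independent Bernoulli variables with parameters $p_i$ and mean $\mu$. Since
$L\ge1$ always, some $p_i$ equals $1$. We have $\E(-1)^L=\prod_i(1-2p_i)$, which
can be negative only if the number $k$ of parameters above $\frac12$ is odd.
Moreover,
\[
|\E(-1)^L|\le e^{-2|\mu-k|},\qquad
|\E(-1)^L|\le\Big(\frac{2\mu-k-1}{k-1}\Big)^{k-1}\quad(k\ge3).
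\]
The first bound holds because $\sum_i\min(p_i,1-p_i)\ge|\mu-k|$. The second is
the inequality of arithmetic and geometric means for the $k-1$ factors $2p_i-1$
that remain among the large parameters after removing one equal to $1$.

We first compute as if $\zeta=0$. For $S_1$ and $S_2$ we have
$2\le\mu\le\frac{16}7$. Using the second bound for $k=3$ and the first
otherwise gives $\E(-1)^L\ge-e^{-2}$. For $W$ we have
$3<\mu=2+2t\le\frac{32}7$. Using the second bound for $k=5$, where
$(11/14)^4<0.382$, and the first otherwise gives
$\E(-1)^L\ge-\max(e^{2-4t},0.382)$.

Let $L_1,L_2,L_W$ be the counts for the three cuts. Since
$L_W\equiv L_1+L_2\pmod 2$, both sets are even in the entropy graph with
probability
\[
\frac{1+\E(-1)^{L_1}+\E(-1)^{L_2}+\E(-1)^{L_W}}{4}
\ge\frac{0.729-\max(e^{2-4t},0.382)}{4}.
\]
If the maximum is $0.382$, the entropy graph alone contributes at least
$0.347/20>0.0173$. Otherwise $t<1$, and the two graphs together contribute at
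least
\[
\frac{(1-t)^2}{10}+\frac{0.729-e^{2-4t}}{20}.
\]
This is increasing in $t$, because $(1-t)e^{4t-2}\le e/4<1$, and it exceeds
$0.0176$ at $t=0.58$.

Finally, changing the means by at most $\zeta$ changes each of the three bounds
on $\E(-1)^L$ by at most $3\zeta$. The probability is therefore at least
$0.0173-\zeta>\frac1{60}$. \qed
\end{proof}

\subsection{From Parities to Tour}

The vector $x/2$ always satisfies the condition of Theorem \ref{thm:join}. We
want to lower it a little on every edge, in expectation. A set with positive
slack tolerates a proportional reduction. So we reduce in thin layers, one for
each threshold $\theta\le\frac17$, and in layer $\theta$ we protect only the odd
sets of slack at most $\theta$.

As in \cite{OSS,KKO}, an edge is reduced when certain cuts around it are even,
and as in \cite{KKO} the remaining odd cuts are repaired by raising other edges.
The new point is that every edge we raise lies inside a set of small slack. By
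Lemma \ref{lem:ear}(a), such an edge can often be reduced with no repair at all,
and this pays for the raises. It remains to turn this into a proof of the
following.

\begin{lemma}\label{lem:round}
For every feasible solution of (\ref{eq:LP}), the algorithm of Section
\ref{sec:construction} returns a tour of $X\cup\{s\}$ of expected cost at most
$(\frac32-\frac1{960}+\zeta)\,c(x)$.
\end{lemma}

The \emph{level} $\ell(e)$ of an edge $e$ inside $X$ is the least slack of a
set containing both its endpoints. Fix a set $S_e$ that attains it. Call $e$
\emph{inner} if $\ell(e)\le\frac17$. All other edges, including those at $s$,
are \emph{outer}.

Fix $\theta\in[0,\frac17]$ and call a set \emph{small} if its slack is at most
$\theta$. A \emph{block} is a small set that contains every small set it meets.
Distinct blocks are disjoint. For an inner edge $e$, let $W_\theta(e)$ be the
union of $S_e$ and all small sets that contain an endpoint of $e$. We need two
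facts about these sets.

\begin{lemma}\label{lem:block}
If $S$ is small but not a block, the edges of level at most $\theta$ in
$\delta(S)$ have total $x$-value at least $1-\theta$.
\end{lemma}

\begin{proof}
Some small $S'$ meets $S$ and is not contained in it. The edges between
$S'\cap S$ and $S'\setminus S$ are in $\delta(S)$ and have level at most
$\theta$. By (\ref{eq:disj}) their value is at least $1-\sigma(S')$. \qed
\end{proof}

\begin{lemma}\label{lem:union}
For an inner edge $e$, the set $W_\theta(e)$ has slack at most
$\ell(e)+2\theta$. The outer edges with at least one endpoint in it have total
$x$-value at most $2(1+\ell(e)+2\theta)$.
\end{lemma}

\begin{proof}
Consider the sets $S_e\cup S$, where $S$ is small and contains an endpoint of
$e$. By (\ref{eq:cross}) each has slack at most $\frac27$. By (\ref{eq:LP})
each is an interval of routes of total weight at least $\frac57$. All these
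routes pass through a fixed endpoint of $e$, where the total weight is $1$. So
any three of the sets are intervals of a common route. They also share a
vertex, so one of them is contained in the union of the other two.

Choose two of the sets, $S_e\cup S_1$ and $S_e\cup S_2$, with the largest
possible union. If a third were not contained in this union, it would form a
larger union with one of the two. Hence $W:=W_\theta(e)=S_e\cup S_1\cup S_2$.

Apply (\ref{eq:cross}) to $S_e$ and $S_1$, and then to $S_e\cup S_1$ and $S_2$.
An outer edge inside $W$ lies inside none of the three sets, so it is
subtracted in one of the two steps. If such edges have total value $\xi$, we
get $\sigma(W)+\xi\le\ell(e)+2\theta$. The outer edges touching $W$ have value
at most $2+2\sigma(W)+\xi$, and both claims follow. \qed
\end{proof}

\begin{proof}[Lemma \ref{lem:round}]
For each $\theta$ we define random numbers $a^\theta_e\le1$. For an outer edge
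$e$, let $\mathcal B_e$ be the event that every block containing an endpoint of
$e$ is even. There are at most two such blocks, so
$\Pr[\mathcal B_e]\ge\frac1{60}$ by Lemma \ref{lem:pair}. Put
\[
a^\theta_e=\frac{\ind[\mathcal B_e]}{60\Pr[\mathcal B_e]}.
\]
This lies in $[0,1]$ and has mean $\frac1{60}$. For $S\subseteq X$, let
$\Delta(S)$ be the sum of $x_fa^\theta_f$ over the outer edges $f$ with at least
one endpoint in $S$. For an inner edge $e$ put
\[
a^\theta_e=\ind[W_\theta(e)\cap T=\emptyset]
-\ind[\ell(e)\le\theta]\,\frac{\Delta(W_\theta(e))}{1-\theta}.
\]

We claim that
\begin{equation}\label{eq:layer}
\sum_{e\in\delta(S)}x_ea^\theta_e\le0
\qquad\text{for every odd $S$ with }\sigma(S)\le\theta.
\end{equation}
Every inner edge $e\in\delta(S)$ has $S\subseteq W_\theta(e)$. So its first term
vanishes, and $\Delta(W_\theta(e))\ge\Delta(S)$. If $S$ is a block, the outer
edges of $\delta(S)$ contribute zero and the claim follows. Otherwise they
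contribute at most $\Delta(S)$, while by Lemma \ref{lem:block} the inner edges
contribute at most $-\Delta(S)$. This proves (\ref{eq:layer}).

Let $\pi$ be the probability measure on $[0,\frac17]$ with density
$8/(1+\theta)^2$, and set
\[
y_e=x_e\Big(\frac12-\frac1{16}\int a^\theta_e\,d\pi(\theta)\Big)\ge0.
\]
Let $S\subseteq X$ be odd, with slack $\sigma$. The thresholds $\theta<\sigma$
have measure at most $8\sigma/(1+\sigma)$, and for them we use $a^\theta_e\le1$.
For the others we use (\ref{eq:layer}). This gives
\[
y(\delta(S))\ge(1+\sigma)
-\frac1{16}\cdot\frac{8\sigma}{1+\sigma}\cdot2(1+\sigma)=1.
\]
Every cut has a side that avoids $s$. So by Theorem \ref{thm:join}, the join
costs at most $\sum_ec_ey_e$.

We finish by showing that $\int\E[a^\theta_e]\,d\pi\ge\frac1{60}$ for every
edge. For outer edges this holds by definition. Let $e$ be inner, with level
$\ell\le\frac17$, and let $f(t)=(1-t)(1-2t)/10$. The function $f$ is convex and
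decreasing on $[0,\frac12]$. By Lemmata \ref{lem:ear}(a) and \ref{lem:union},
\[
\int\E[a^\theta_e]\,d\pi\ \ge\ \int f(\ell+2\theta)\,d\pi
\ -\ \frac1{60}\int_\ell^{1/7}\frac{2(1+\ell+2\theta)}{1-\theta}\,d\pi .
\]
The density of $\pi$ is decreasing, so its mean is at most $\frac1{14}$. By
Jensen's inequality the first integral is at least
\[
f\Big(\ell+\frac17\Big)=\frac1{10}\Big(\frac{30}{49}-\frac{17}7\ell+2\ell^2\Big)
\ge0.0612-0.243\,\ell.
\]
Since $1+\ell+2\theta\le(1+\ell)(1+\theta)^2$, the subtracted term is at most
\[
\frac4{15}(1+\ell)\ln\frac{7(1-\ell)}6
\le\frac4{15}(1+\ell)(0.1542-\ell)\le0.0412-0.225\,\ell.
\]
The difference is at least $0.02-0.018/7>\frac1{60}$.

Hence $\E[y_e]\le(\frac12-\frac1{960})x_e$ for every $e$. Adding the expected
cost of $G$, which is at most $(1+\zeta)c(x)$, proves the lemma. \qed
\end{proof}

\begin{proof}[Theorem \ref{thm:main}]
Compute $X_0$ and the pieces, and solve $X_0$ within $1+\epsilon$ by Theorem
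\ref{thm:BGK}. For each piece, compute the list of Lemma \ref{lem:routes} and
solve the LP. Its value is at most $(1+4\epsilon)\OPT(X_j)+2R_j$. Round the
solution by Lemma \ref{lem:round} with $\zeta\le\epsilon$. By Lemma
\ref{lem:pieces}, the tours combine into a tour of $V$ of expected cost at most
$(\frac32-\frac1{960}+O(\epsilon))\OPT$. Rescaling $\epsilon$ completes the
proof, since $\frac32-\frac1{960}<1.49896$. \qed
\end{proof}

\section{Conclusions}

Unless NP${}={}$RP, the threshold for randomized approximation of metric TSP
lies between $\frac{111}{110}$ and $1.499$. Repetition turns our bound on the
expectation into one that holds with high probability. By the reduction of
Traub, Vygen and Zenklusen \cite{TVZ}, which loses an arbitrarily small
constant, Path TSP then has a randomized $1.499$-approximation as well.

The threshold itself remains undetermined. Our running time is a polynomial of
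very large degree. We also compare with the optimal tour, so we obtain no new
bound on the integrality gap of the subtour LP. On the other hand, the passage
to routes is essentially lossless, and any better rounding of (\ref{eq:LP})
immediately gives a better algorithm for all metrics. Finding the integrality
gap of this LP seems to us the natural next question.

\begin{thebibliography}{99}

\bibitem{Ald} D.~Aldous. The random walk construction of uniform spanning trees
and uniform labelled trees. \emph{SIAM J. Discrete Math.} 3, 1990.

\bibitem{AGMOS} A.~Asadpour, M.~Goemans, A.~M\k{a}dry, S.~Oveis Gharan,
A.~Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric
traveling salesman problem. \emph{SODA}, 2010.

\bibitem{BGK} Y.~Bartal, L.-A.~Gottlieb, R.~Krauthgamer. The traveling salesman
problem: low-dimensionality implies a polynomial time approximation scheme.
\emph{SIAM J. Comput.} 45, 2016.

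\bibitem{BBL} J.~Borcea, P.~Br\"and\'en, T.~Liggett. Negative dependence and
the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22, 2009.

\bibitem{BSS} R.-D.~Buhai, D.~Steurer, O.~Svensson. Preprint on graphic TSP,
2026. As reported in arXiv:2612.35578.

\bibitem{CC} M.~Chleb\'{\i}k, J.~Chleb\'{\i}kov\'a. Weighted amplifiers and
inapproximability results for travelling salesman problem. \emph{J. Comb.
Optim.} 43, 2022.

\bibitem{Chr} N.~Christofides. Worst-case analysis of a new heuristic for the
travelling salesman problem. Report 388, Carnegie Mellon University, 1976.

\bibitem{Bro} A.~Broder. Generating random spanning trees. \emph{FOCS}, 1989.

\bibitem{EJ} J.~Edmonds, E.~Johnson. Matching, Euler tours and the Chinese
postman. \emph{Math. Program.} 5, 1973.

\bibitem{GST} S.~Gupta, M.~Sohrabi, L.~Tun\c{c}el. Preprint on the subtour
integrality gap, 2026. As reported in arXiv:2612.35578.

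\bibitem{GKL} L.~Gurvits, N.~Klein, J.~Leake. From trees to polynomials and
back again: new capacity bounds with applications to TSP. \emph{ICALP}, 2024.

\bibitem{Jones} P.~Jones. Rectifiable sets and the traveling salesman problem.
\emph{Invent. Math.} 102, 1990.

\bibitem{KKO} A.~Karlin, N.~Klein, S.~Oveis Gharan. A (slightly) improved
approximation algorithm for metric TSP. \emph{STOC}, 2021.

\bibitem{KLS} M.~Karpinski, M.~Lampis, R.~Schmied. New inapproximability bounds
for TSP. \emph{J. Comput. Syst. Sci.} 81, 2015.

\bibitem{KT} N.~Klein, M.~Taziki. Dual charging for half-integral TSP.
\emph{APPROX}, 2025.

\bibitem{Lampis} M.~Lampis. Improved inapproximability for TSP.
arXiv:1206.2497, 2012.

\bibitem{MS} T.~M\"omke, O.~Svensson. Approximating graphic TSP by matchings.
\emph{FOCS}, 2011.

\bibitem{NNI} H.~Nagamochi, K.~Nishimura, T.~Ibaraki. Computing all small cuts
in an undirected network. \emph{SIAM J. Discrete Math.} 10, 1997.

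\bibitem{NRT} A.~Nagda, P.~Raghavan, A.~Thakurta. Reinforced generation of
combinatorial structures: hardness of approximation. arXiv:2509.18057, 2025.

\bibitem{OSS} S.~Oveis Gharan, A.~Saberi, M.~Singh. A randomized rounding
approach to the traveling salesman problem. \emph{FOCS}, 2011.

\bibitem{PV} C.~Papadimitriou, S.~Vempala. On the approximability of the
traveling salesman problem. \emph{Combinatorica} 26, 2006.

\bibitem{Schul} R.~Schul. Subsets of rectifiable curves in Hilbert space: the
analyst's TSP. \emph{J. Anal. Math.} 103, 2007.

\bibitem{SV} A.~Seb\H{o}, J.~Vygen. Shorter tours by nicer ears.
\emph{Combinatorica} 34, 2014.

\bibitem{Ser} A.~Serdyukov. On some extremal walks in graphs (in Russian).
\emph{Upravlyaemye Sistemy} 17, 1978.

\bibitem{TVZ} V.~Traub, J.~Vygen, R.~Zenklusen. Reducing Path TSP to TSP.
\emph{STOC}, 2020.

\bibitem{Wol} L.~Wolsey. Heuristic analysis, linear programming and branch and
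bound. \emph{Math. Program. Study} 13, 1980.

\end{thebibliography}

\end{document}
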